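# Forced vibrations of a nonlinear string for almost every period

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the forced wave equation $u_{tt}-u_{xx}+mu+f(\omega t,x,u)=0$, on an interval or a circle, has a smooth $2\pi/\omega$-periodic solution for almost every $\omega>0$. We assume only that $-\partial_x^2+m$ is invertible and that $f$ is bounded and uniformly Gevrey. The nonlinearity need not be small, monotone or regularizing. The solution is obtained as a limit of damped vibrations, without a Nash–Moser iteration.

## 1. Introduction

Consider
$$u_{tt}-u_{xx}+mu+f(\omega t,x,u)=0 \tag{1}$$
with Dirichlet or Neumann conditions on $[0,\pi]$, or with $x\in\mathbb R/2\pi\mathbb Z$. Here $m\in\mathbb R$, and $f$ is real, $C^\infty$, and $2\pi$-periodic in its first argument. We ask whether (1) has a solution with the period of the forcing. The obstacle is that, for almost every $\omega$, the eigenvalues $j^2+m-\omega^2k^2$ of the linear part accumulate at zero.

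### Previous results

- **Rational frequencies.** There is a global theory, going back to Rabinowitz [R] and Brezis–Nirenberg [BN], mostly for monotone nonlinearities. See [CCDS] for the non-monotone case. Recent computer-assisted constructions of large solutions of related equations also use rational frequencies [FM].
- **Badly approximable frequencies.** McKenna [McK] and Ben-Naoum–Mawhin [BM] treat a null set of irrational frequencies for which small divisors do not occur.
- **Positive measure sets of frequencies.** KAM and Nash–Moser methods apply when the nonlinearity or the solution is small [K, PY, W, CW, BB, BaB].
- **Regularizing nonlinearities.** Fabert and Lamoree are developing Floer theory for Hamiltonian PDEs, in order to combine global topological methods with small divisors [FL1, FL2]. In [FL1] they obtain forced vibrations for Diophantine periods and bounded nonlinearities of any size. The nonlinearity must be smoothing: in their sine-Gordon example, $\sin u$ is replaced by $\sin(u*\psi)*\psi$.

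To my knowledge, no previous result covers a general local nonlinearity of arbitrary size on a set of frequencies of positive measure.

### New results

We make two assumptions.

**(H1)** The operator $-\partial_x^2+m$, with the chosen boundary conditions, has trivial kernel.

**(H2)** There are $C_f,G\ge1$ such that $\sup|\partial_t^p\partial_u^qf|\le C_f^{p+q+1}((p+q)!)^G$ for all $p,q\ge0$.

**Theorem A.** *Assume (H1) and (H2). For Lebesgue almost every $\omega>0$, equation (1) has a $C^\infty$ solution of period $2\pi/\omega$.*

For example, the theorem applies to
$$u_{tt}-u_{xx}+\alpha\sin u=h(\omega t,x),\qquad u(t,0)=u(t,\pi)=0,$$
for every $\alpha\in\mathbb R$ and every real analytic, time-periodic $h$.

Theorem A follows from a nonlinear limiting absorption principle. Rescale time and add damping:
$$L_\eta u+f(t,x,u)=0,\qquad L_\eta=\omega^2\partial_t^2-\partial_x^2+m+\eta\partial_t. \tag{2}$$
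Let $\mathcal S\subset(0,1]\times L^2$ be the set of pairs $(\eta,u)$ for which $u$ is a $2\pi$-periodic weak solution of (2). A *branch* is a compact connected subset of $\mathcal S$ that meets $\{\eta=1\}$.

**Theorem B.** *Assume (H1) and (H2). For almost every $\omega>0$ there are constants $C_s$ such that $\|u\|_{C^s}\le C_s$ for all $s$ and all points $(\eta,u)$ of all branches. Every $\eta\in(0,1]$ is reached by some branch.*

**Remarks.**

1. "Almost every" cannot be replaced by "every". If $f=h(t,x)$ has all its Fourier coefficients nonzero, the quotients $\hat h(k,j)/(j^2+m-\omega^2k^2)$ are unbounded for a residual set of $\omega$. Hypothesis (H1) is also needed, as one sees by taking $f=h(x)$ in the kernel.
2. Suppose (H2) holds only locally in $u$, as for $f=u^3-h$. Applying Theorem B to countably many Gevrey truncations of $f$ shows that, for almost every $\omega$, any family of branches bounded in $L^\infty$ is bounded in $C^\infty$.
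3. The exceptional null set depends on $f$. We do not treat higher space dimensions or the multiplicity conjectures of [FL2].

### Outline of the proof

In one space dimension each dyadic frequency range contains, on average, boundedly many nearly resonant modes. Since $f$ is bounded, a damped solution must be small on some long range of frequencies. We show that almost no energy crosses such a range, so extremely weak damping removes everything above it (Section 3).

Damped solutions are therefore nearly critical points of an action in few variables. The derivative of the action with respect to $\omega^2$ is the kinetic energy. A Sard-type theorem shows that, for almost every $\omega$, the kinetic energies of all damped solutions form a set of finite measure (Sections 4 and 5). The energy is then bounded along branches, by connectedness. A refinement gives smoothness (Section 6).

The separation of singular sites is an idea of Craig–Wayne [CW]. Our use of the parameter $\omega$ is inspired by Struwe's monotonicity trick [S]. Section 4 is in the spirit of Yomdin's quantitative Sard theorem [Y] and Bourgain's use of semialgebraic sets [Bo].

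## 2. Preliminaries

We restrict $\omega$ to a compact interval $I\subset(0,\infty)$.

In the Dirichlet case, extend $u$ oddly in $x$ and put $f(t,-x,u)=-f(t,x,-u)$. In the Neumann case, extend $u$ and $f$ evenly. The extended $f$ may jump at $x\in\pi\mathbb Z$, but it still satisfies (H2). We work on $\mathbb T^2$ with normalized measure, in the space $H$ of real $L^2$ functions with the appropriate parity, if any. The $L^2$ norm is $\|\cdot\|$, and the distance to the nearest integer is $\|\cdot\|_{\mathbb Z}$. We abbreviate $f(t,x,u(t,x))$ to $f(u)$ and set
$$E(u)=\|u_t\|^2,\qquad V=f_u(u),\qquad \mu(u)=\int V,\qquad b=1+\sup|f_u|.$$

A *site* is a point $v=(k,j)\in\mathbb Z^2$, with $j\ne0$ in the Dirichlet case. The symbol of $L_\eta$ is $D(v)+\mathrm i\eta k$, where
$$D(v)=j^2+m-\omega^2k^2.$$
We write $P_Z$ for the Fourier projection onto a set $Z$ of sites. The projections $P_{\le N}$ and $P_{>N}$ refer to the time frequency $|k|$ only. If $k\neq0$, $K\ge1$ and $|D(v)|\le K$, then
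$$\big||j|-\omega|k|\big|\le CK/|k|. \tag{3}$$

**Lemma 1.** *For almost every $\omega\in I$ there is $C$ such that the following hold for all $\rho\ge2$, $K>0$ and $0<\gamma\le1$.*

*(a) $\|k\omega\|_{\mathbb Z}\ge 1/(Ck\log^2(2k))$ for $k\ge1$.*

*(b) At most $C\rho\log^2\!\rho\,(K^{1/2}+K^{3/2})$ sites satisfy $|k|\le e^\rho$ and $|D(v)|\le K$.*

*(c) $\sum_{v:\,|k|\le e^\rho}D(v)^{-2}\le C\rho^5$.*

*(d) At most $C\gamma^{1/4}\rho^2\log^2\!\rho$ pairs of sites satisfy*
$$1\le|k|<|k'|\le e^\rho,\qquad |D(v)|,|D(v')|\le b,\qquad |D(v)-D(v')|\le\gamma .$$

*(e) Let $K,Q\ge1$. If $v\ne v'$, $|D(v)|,|D(v')|\le K$ and $Q\le|k|,|k'|\le e^\rho$, then $|v-v'|\ge Q/(CK\rho^2)$.*

*Proof.* Part (a) follows from the Borel–Cantelli lemma.

(b) Fix $k\ne0$. At most $C(|k|+\sqrt K)$ values of $j$ can occur, each for a set of $\omega$ of measure at most $C\min(1,K/k^2)$. The product is at most $CK/|k|$. By (H1), the value $k=0$ contributes at most $CK$ sites. So the integral of the counting function over $I$ is at most $C\rho K$.

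Divide the counting function by $\rho\log^2\!\rho\,(K^{1/2}+K^{3/2})$ and sum over dyadic $\rho$ and $K$. The sum is integrable, hence finite almost everywhere. Monotonicity gives (b) for all $\rho$ and $K$.

(c) By (b), $|D(v)|\ge c(\rho\log^2\!\rho)^{-2}$ when $|k|\le e^\rho$. Summing (b) over dyadic ranges of $|D|$ gives the bound $C(\rho\log^2\!\rho)^4$.

(d) We may take $1\le k<k'$ and $j,j'\ge0$. Put $g=\gcd(k,k')$. By (3), $j\le Ck$ and $|jk'-j'k|\le Ck'/k$. The integer $jk'-j'k$ is a multiple of $g$, and its value determines $j$ modulo $k/g$. So at most $C(g+k'/k)$ pairs $(j,j')$ can occur. Each occurs on a set of $\omega$ of measure at most
$$C\min\Big(\frac1{k'^2},\frac{\gamma}{k'(k'-k)}\Big)\le C\gamma^{1/2}k'^{-3/2}(k'-k)^{-1/2}.$$
Write $k=ga$ and $k'=ga'$. The integral of the number of pairs is at most $C\gamma^{1/2}$ times
$$\sum_{g\le e^\rho}\frac1g\sum_{a<a'\le e^\rho}a'^{-3/2}(a'-a)^{-1/2}+\sum_{k<k'\le e^\rho}\frac1{k(k'-k)}\le C\rho^2 .$$
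Conclude by summing over dyadic $\rho$ and $\gamma$, as in (b).

(e) We may assume that $Q/K$ is large. By (3), $j=\pm\omega k+O(K/Q)$, and likewise for $j'$. If the signs differ, then $|j-j'|=\omega|k+k'|+O(1)$, and we use $|k-k'|+|k+k'|\ge2Q$. If the signs agree, then $k\ne k'$ and $\|(k-k')\omega\|_{\mathbb Z}\le CK/Q$, and we use (a). ∎

From now on $\omega$ satisfies Lemma 1. Constants may depend on $f,m,I,\omega$, but never on $\eta$, on the solution or on the branch.

By (c) and Cauchy–Schwarz,
$$\sum_{v:\,|k|\le e^\rho}|\hat w(v)|\le C\rho^{5/2}\|L_\eta w\|. \tag{4}$$
Let $(\eta,u)\in\mathcal S$. The symbol has modulus at least $\eta|k|$, so $\|u_t\|\le C/\eta$. Also $\|\partial_t[f(u)]\|\le C(1+\|u_t\|)$. Applying (4) to dyadic time-frequency blocks of $u$, and pairing (2) with $u$, we get
$$\|P_{>N}u\|_\infty\le CN^{-1/2}(1+\|u_t\|),\qquad \|u\|_\infty+\|u_x\|\le C(1+\|u_t\|). \tag{5}$$

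**Lemma 2.** *The map $(\eta,u)\mapsto u_t\in L^2$ is continuous on $\mathcal S$. Every $\eta_0\in(0,1]$ is reached by a branch.*

*Proof.* For $\eta>0$, the operator $L_\eta^{-1}$ is compact and $\partial_tL_\eta^{-1}$ is bounded. Both depend continuously on $\eta$ in norm. Since $u=-L_\eta^{-1}f(u)$, the first claim follows.

The map $(\eta,u)\mapsto-L_\eta^{-1}f(u)$ is continuous on $[\eta_0,1]\times H$ and has relatively compact range. By the Leray–Schauder continuation theorem [LS], the fixed point set of such a map contains a compact connected set meeting both $\{\eta=\eta_0\}$ and $\{\eta=1\}$. ∎

## 3. Damped solutions have almost no high frequencies

Throughout, $\ell$ is a sufficiently large integer, and
$$A=100+4G,\qquad \theta=\ell^{-3A},\qquad n=\ell^{1/20},\qquad M=e^{n}.$$
A quantity is *negligible* if it is $O(e^{-a\ell})$ for every $a>0$, uniformly over the solutions considered.

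We use Faà di Bruno's formula as a sum over set partitions, together with two bounds. First, the $(t,u)$-derivatives of $f$ of order $1\le p\le\ell+1$ are at most $\ell^{(G+1)p}$. Second, for $r\le\ell+1$, the sum over partitions $\pi$ of $\{1,\dots,r\}$ into $p$ blocks satisfies
$$\sum_{\pi}\prod_{B\in\pi}|B|!=\binom{r-1}{p-1}\frac{r!}{p!}\le r!\,\ell^p. \tag{6}$$

For $\tau>0$ put $\delta w(t,x)=w(t+\tau,x)-w(t,x)$ and
$$Z(\tau,K)=\{v:\ |k|\le e^{\ell^2},\ |D(v)|\le K,\ |e^{\mathrm ik\tau}-1|>\theta\}.$$

**Lemma 3.** *Let $(\eta,u)\in\mathcal S$ with $\|u_t\|\le e^{10\ell}$. Let $0<\tau\le\theta$ and $\ell^{-20}\le\gamma\le1/\log\ell$, and put $Z=Z(\tau,\gamma^{-2})$. Suppose that*

*(i) $|D(v)+\mu(u)|\ge\gamma$ on $Z$;*

*(ii) $\#Z\cdot\big(\tau+\|\delta u\|+\max_{v\ne v'\in Z}|\hat V(v-v')|\big)\le\gamma^2$.*

*Then*
$$\|\delta^ru\|_\infty\le r!\,\ell^{-A(r+1)}\qquad(1\le r\le\ell). \tag{7}$$

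*Proof.* By (4) and (5), $\|u\|_\infty\le C\ell^5$. By Lemma 1(b), $\#Z\le\ell^{63}$. We use induction on $r$. For $r=1$ we prove the stronger bound $\tau+\|\delta u\|_\infty\le\ell^{-2A}$.

*The equation for $\delta^ru$.* Treat $x$ as a parameter. For $s\in[0,1]^r$ put
$$U(s)=\Big(t+\tau\sum_i s_i,\ \prod_{i=1}^r(1+s_i\delta)u\Big).$$
Then
$$\delta^r[f(u)]=\int_{[0,1]^r}\partial_{s_1}\cdots\partial_{s_r}f(U(s))\,ds=W\delta^ru+h_r,\qquad W=\int_{[0,1]^r} f_u(U(s))\,ds.$$
Here $|h_1|\le C\tau$. For $r\ge2$, the term $h_r$ collects the partitions with at least two blocks.

Each $1+s_i\delta$ is an average of translations. So the derivative of $U$ in the variables of a block $B$ is bounded by $\|\delta^{|B|}u\|_\infty$, plus $\tau$ if $|B|=1$. For $r\ge2$, the induction hypothesis and (6) give
$$\|h_r\|_\infty\le r!\,\ell^{-Ar}\sum_{p\ge2}\ell^{(G+2-A)p}\le r!\,\ell^{-A(r+1)-50}. \tag{8}$$
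Moreover $\|W-V\|\le Cr(\tau+\|\delta u\|)$. Hence $\#Z\,\|W-V\|\le C\gamma^2$, by (ii) when $r=1$ and by the induction hypothesis when $r\ge2$.

*A linear estimate.* The function $w=\delta^ru$ solves $(L_\eta+W)w=-h_r$. Let $X$ be the set of sites with $|e^{\mathrm ik\tau}-1|\le\theta$ or $|k|>e^{\ell^2}$. Let $Y$ be the complement of $X\cup Z$. On $Y$ we have $|D|>\gamma^{-2}$, so
$$\|P_Yw\|\le\gamma^2(\|h_r\|+b\|w\|).$$
The norm of the matrix $P_Z(W-\mu)P_Z$ is at most $\#Z$ times its largest entry, hence at most $C\gamma^2\le\gamma/2$. By (i),
$$\|P_Zw\|\le2\gamma^{-1}\big(\|h_r\|+b\|P_Xw\|+b\|P_Yw\|\big).$$
Adding these bounds and absorbing a term $C\gamma\|w\|$ gives
$$\|w\|\le C\gamma^{-1}(\|h_r\|+\|P_Xw\|).$$

By (5), $\|P_{>e^{\ell^2}}w\|_\infty\le e^{-\ell^2/3}$. Therefore $\|P_Xw\|\le\theta\|\delta^{r-1}u\|+e^{-\ell^2/3}$. Since $\|L_\eta w\|\le\|h_r\|+b\|w\|$, inequality (4) with $\rho=\ell^2$ yields
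$$\|\delta^ru\|_\infty\le C\ell^{25}\big(\|h_r\|+\theta\|\delta^{r-1}u\|+e^{-\ell^2/3}\big).$$
For $r=1$ this is at most $C\ell^{30}\theta$, as required. For $r\ge2$, (8) closes the induction. ∎

Estimate (7) says that the time spectrum of $u$ is concentrated near the multiples of $2\pi/\tau$. The next lemma shows that damping leaves only the part near zero.

**Lemma 4.** *In the situation of Lemma 3, suppose that $\tau/\pi$ is irrational. Then $\eta\tau\|P_{>2\pi/\tau}u_t\|^2$ is negligible.*

*Proof.* Put $F(t,x,u)=\int_0^uf(t,x,s)\,ds$ and $\Lambda_\ell=\sum_{r=1}^\ell(-1)^{r-1}\delta^r/r$. We first prove an approximate chain rule:
$$\Lambda_\ell[F(u)]-\tau F_t(u)-f(u)\Lambda_\ell u\quad\text{is negligible in }L^\infty. \tag{9}$$

Fix $(t,x)$ and put
$$c(s)=\Big(t+s\tau,\ \sum_{r=0}^\ell\binom sr\delta^ru\Big),\qquad \psi(s)=F(c(s)).$$
By (7) and $|\binom sr|\le(|s|+\ell)^r/r!$, we have $|c(s)-c(0)|\le1$ for complex $|s|\le\ell^A/4$. Cauchy's estimates give $|c^{(r)}|\le r!(8\ell^{-A})^r$ on $[0,\ell]$ for $r\geq1$. Using (6) and $\|u\|_\infty\le C\ell^5$, we get
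$$\sup_{[0,\ell]}|\psi^{(\ell+1)}|\le C\ell^6(16\ell^{G+3-A})^{\ell+1},$$
which is negligible.

Let $q$ be the polynomial of degree at most $\ell$ interpolating $\psi$ at $0,\dots,\ell$. The interpolation error formula gives $|\psi'(0)-q'(0)|\le\sup|\psi^{(\ell+1)}|$. At the nodes, $c(s)=(t+s\tau,u(t+s\tau,x))$, so $q'(0)=\Lambda_\ell[F(u)]$. Also $\psi'(0)=\tau F_t(u)+f(u)\Lambda_\ell u$. This proves (9).

Let $[k\tau]\in(-\pi,\pi)$ be $k\tau$ reduced modulo $2\pi$, and let $\Lambda$ be the multiplier $\mathrm i[k\tau]$. With $\zeta=e^{\mathrm ik\tau}-1$, this symbol is $\log(1+\zeta)$. Treating $|\zeta|\le1/2$ and $|\zeta|>1/2$ separately shows that the symbol of $\Lambda-\Lambda_\ell$ is at most $(\ell+4)|2\zeta|^\ell$ in modulus. By (7), $\|(\Lambda-\Lambda_\ell)u\|$ is negligible.

Now put $\phi=\tau u_t-\Lambda u$. We have $\int\Lambda_\ell[F(u)]=0$ and $\int f(u)u_t=-\int F_t(u)$. So (9) shows that $\int f(u)\phi$ is negligible. By (2),
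$$-\int f(u)\phi=\int (L_\eta u)\phi=\eta\sum_v k\,(k\tau-[k\tau])\,|\hat u(v)|^2 .$$
Every term is nonnegative, and $k(k\tau-[k\tau])\ge\tau k^2/2$ when $|k|\tau\ge2\pi$. ∎

**Proposition 5.** *If $(\eta,u)\in\mathcal S$ and $\eta\ge e^{-9\ell}$, then $\|P_{>M}u_t\|$ is negligible.*

*Proof.* We have $\|u_t\|\le e^{10\ell}$. We find a shift $\tau$ satisfying the hypotheses of Lemma 3. Put $\gamma=(\log\ell)^{-20}$ and $K=\gamma^{-10}$. For integers $1\le i\le n/(30A\log\ell)$ define
$$Q_i=\ell^{10Ai}\le M^{1/3},\qquad \mathcal W_i=[Q_i\ell^{-4A},Q_i\ell^{4A}].$$
The windows $\mathcal W_i$ are disjoint and lie in $[1,M]$.

By Dirichlet's theorem there is an integer $1\le q_i\le Q_i$ with $\|q_i\omega\|_{\mathbb Z}\le1/Q_i$. Put $\tau_i=2\pi\|q_i\omega\|_{\mathbb Z}$. Then $\tau_i/\pi$ is irrational, and Lemma 1(a) gives $2\pi/M\le\tau_i\le\theta$. The key property of this shift is
$$|e^{\mathrm ik\tau_i}-1|\le2\pi\min\big(|k|/Q_i,\ Q_i\|k\omega\|_{\mathbb Z}\big).$$

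Let $Z_i=Z(\tau_i,\gamma^{-2})$ and $Z_i^+=Z(\tau_i,K)\supset Z_i$. The last inequality and (3) show that
$$\theta Q_i/2\pi\le|k|\le CKQ_i/\theta\qquad\text{on }Z_i^+ .$$
So $|k|\in\mathcal W_i$ for $v\in Z_i^+$. By (3) and Lemma 1(e), also $|v-v'|\in\mathcal W_i$ for distinct $v,v'\in Z_i^+$.

Each of the following conditions fails for only $o(n/\log\ell)$ indices $i$.

1. $\#Z_i\le\gamma^{-4}$. Indeed, $\sum_i\#Z_i\le C\gamma^{-3}n\log^2n$ by Lemma 1(b).
2. $|D|\ge\gamma$ and $|D+\mu(u)|\ge\gamma$ on $Z_i^+$. Two indices violating the same inequality give a pair counted in Lemma 1(d), with $2\gamma$ in place of $\gamma$. So at most $2+C\gamma^{1/8}n\log n$ indices fail.
3. $\|P_{Z_i^+}f(u)\|^2+\sum_{v\in\mathbb Z^2,\,|v|\in\mathcal W_i}|\hat V(v)|^2\le n^{-1/2}$. Since $f$ and $f_u$ are bounded, Parseval's identity shows that at most $Cn^{1/2}$ indices fail.

Choose $i$ satisfying all three, and take $\tau=\tau_i$. Hypothesis (i) of Lemma 3 holds by condition 2. Split the sites into those with $|e^{\mathrm ik\tau}-1|\le\theta$, those with $|k|>e^{\ell^2}$, those with $|D|>K$, and $Z_i^+$. This gives
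$$\|\delta u\|\le C\ell^5\theta+e^{-\ell^2/3}+C/K+2\gamma^{-1}n^{-1/4}\le C\gamma^{10}.$$
With conditions 1 and 3, this proves (ii). Lemma 4 finishes the proof, because $2\pi/\tau\le M$ and $\eta\tau\ge e^{-10\ell}$. ∎

## 4. A Sard theorem for the kinetic energy

**Lemma 6.** *Let $\Psi(\lambda,y)$ be a real polynomial of degree at most $\Delta$ on $\mathbb R\times\mathbb R^d$, where $d,\Delta\ge1$. For $B,\varepsilon>0$, the planar set*
$$\mathcal K=\{(\lambda,\partial_\lambda\Psi(\lambda,y)):\ |y|\le B,\ |\nabla_y\Psi(\lambda,y)|\le\varepsilon\}$$
*has area at most $48\,d\,(2\Delta)^{d+3}B\varepsilon$.*

*Proof.* Put $p=\partial_\lambda\Psi$. For $a\in\mathbb R^d$ let $J_a=\varepsilon^{-2}|\nabla_y\Psi|^2+B^{-2}|y-a|^2$. Consider the Lagrange system
$$p(\lambda,y)=\xi,\qquad\nabla_yJ_a=\nu\nabla_yp \tag{10}$$
in the unknowns $(\lambda,\xi,y,\nu)\in\mathbb R^{d+3}$.

For almost every $(\lambda,\xi)$, the number $\xi$ is a regular value of $p(\lambda,\cdot)$. Then $\mathcal N=\{y:p(\lambda,y)=\xi\}$ is a smooth hypersurface. Solving the second equation of (10) for $a$ defines a smooth map $\mathcal N\times\mathbb R\to\mathbb R^d$. If $a$ is a regular value of this map, the Jacobian of (10) in $(y,\nu)$ is invertible at every solution. By the theorems of Sard and Fubini, we can fix $a$ with $|a|\le B$ such that this holds for almost every $(\lambda,\xi)$.

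Let $\Sigma$ be the set of solutions of (10) at which this Jacobian is invertible and $J_a<9$. It is a smooth surface. For $(\lambda,\xi)\in\mathcal K$, the minimum of $J_a$ on $\mathcal N$ is attained and is at most $5$. So the projection of $\Sigma$ covers almost all of $\mathcal K$.

On $\Sigma$ we have $\mathrm d\Psi=\xi\,\mathrm d\lambda+\sum_i\Psi_{y_i}\mathrm dy_i$. Taking the exterior derivative gives
$$\operatorname{area}\mathcal K\le\int_\Sigma|\mathrm d\xi\wedge \mathrm d\lambda|\le\sum_{i=1}^d\int_\Sigma|\mathrm d\Psi_{y_i}\wedge \mathrm dy_i| .$$
The map $(\Psi_{y_i},y_i)$ sends $\Sigma$ into $[-3\varepsilon,3\varepsilon]\times[-4B,4B]$. Each regular preimage of a point is a nondegenerate solution of $d+3$ polynomial equations of degree at most $2\Delta$ in $d+3$ unknowns. By Bézout's theorem there are at most $(2\Delta)^{d+3}$ such solutions. The area formula completes the proof. ∎

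Call $w\in H$ an *$\varepsilon$-solution* if $w=P_{\le M}w$ and
$$L_0w+P_{\le M}f(w)=P_{\le M}h\qquad\text{for some }h\in H\text{ with }\|h\|_{L^1}\le\varepsilon .$$
Let $\mathcal E_\ell(\omega,\varepsilon)$ be the set of real numbers within $\varepsilon$ of $E(w)$ for some $\varepsilon$-solution $w$.

**Proposition 7.** *Fix a sequence $\varepsilon_\ell\in[e^{-4\ell},1]$. For almost every $\omega$ and all large $\ell$, the set $\mathcal E_\ell(\omega,\varepsilon_\ell)$ has outer measure at most $\varepsilon_\ell\exp(\ell^{1/4})$.*

*Proof.* Write $\lambda=\omega^2$ and $\varepsilon=\varepsilon_\ell$. The constants in Steps 1–3 do not depend on $\omega$.

*Step 1: an analytic nonlinearity.* Fix an even $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-1,1]$. Define $\tilde f$ by applying the Fourier multiplier $\chi(\cdot/M)$ to $f$ in the variable $u$. Then $\tilde f$ is entire in $u$. On the strip $|\operatorname{Im}u|\le1/M$, both $\tilde f$ and $\tilde f_u$ are bounded by a constant $b'$ independent of $\ell$.

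The function $(1-\chi(s))s^{-\ell}$ has $H^1$ norm $O(\ell)$, so its inverse Fourier transform has $L^1$ norm $O(\ell)$. Hence
$$\|f-\tilde f\|_\infty\le C\ell M^{-\ell}\|\partial_u^\ell f\|_\infty,$$
which is negligible. Let $\tilde F=\int_0^u\tilde f$.

*Step 2: reduction to at most $n^2$ variables.* Cover the range of $\lambda$ by at most $CM^2$ intervals of length $M^{-2}$. Keep an interval if it contains a point at which
$$S=\{v:\ |k|\le M,\ |D(v)|\le2b'+2\}$$
has at most $n^2$ elements. For each kept interval $I'$ fix one such $S$. Identify $P_SH$ isometrically with $\mathbb R^d$, where $d\le n^2$.

Put $P'=P_{\le M}-P_S$ and $\mathcal G_\lambda=L_0^{-1}P'$. For complex $\lambda$ within $M^{-2}$ of $I'$, we have $|D|\ge2b'$ on the sites of $P'$, and the sum of $|D|^{-2}$ over these sites is at most $CM^2$. So $\mathcal G_\lambda$ has norm at most $1/(2b')$ on $L^2$. It has norm at most $CM$ from $L^1$ to $L^2$ and from $L^2$ to $L^\infty$.

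For real $\lambda\in I'$ and $y\in P_SH$, the map
$$\zeta\mapsto-P'\tilde f(y+\mathcal G_\lambda\zeta)$$
is a $\frac12$-contraction of $P'H$. Let $\zeta(\lambda,y)$ be its fixed point, and put
$$\bar w=y+\mathcal G_\lambda\zeta(\lambda,y),\qquad\Phi(\lambda,y)=-\int\big(\bar wL_0\bar w+2\tilde F(\bar w)\big).$$
The action is stationary at $\bar w$ in the directions of $P'H$. Therefore
$$\partial_\lambda\Phi=E(\bar w),\qquad\nabla_y\Phi=-2P_S\big(L_0\bar w+\tilde f(\bar w)\big). \tag{11}$$

*Step 3: polynomial approximation.* Perturb a real point $(\lambda,y)$ by a complex amount of size at most $M^{-6}$. Let $\zeta$ range over the complex $L^2$ ball of radius $M^{-3}$ about the real fixed point. The argument of $\tilde f$ moves by $O(M^{-2})$ in $L^\infty$, so it stays in the strip. The map is still a $\frac12$-contraction. It moves the centre of the ball by $O(M^{-4})$, so it preserves the ball.

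Thus $\Phi$ extends holomorphically to the $M^{-6}$-neighbourhood of the box $I'\times[-M,M]^d$, where $|\Phi|\le M^3$. The coefficients of its tensor Chebyshev expansion on this box are therefore at most $2^{d+1}M^3(1+M^{-9})^{-|\alpha|}$. Truncation at total degree $M^{10}$ gives a real polynomial $\Psi$ with
$$\|\Phi-\Psi\|_{C^1}\le M^{C(d+1)}e^{-M/3}$$
on the box. This error is negligible.

*Step 4: conclusion.* Let $\omega$ satisfy Lemma 1 and let $\ell$ be large. By part (b), $\lambda$ lies in a kept interval. By part (c), every $\varepsilon$-solution satisfies $\|w\|\le M$. Put $y=P_Sw$. Replacing $f$ by $\tilde f$ changes $h$ by a negligible amount, so the contraction estimate gives $\|w-\bar w\|\le CM\varepsilon$.

Set $\varepsilon'=M^5\varepsilon$. By (11), for every $\xi\in\mathcal E_\ell(\omega,\varepsilon)$ there is $y$ with
$$|y|\le M,\qquad|\nabla_y\Psi|\le\varepsilon',\qquad|\xi-\partial_\lambda\Psi|\le\varepsilon'.$$
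Introduce one more variable $y_0$. Then $(\lambda,\xi)$ belongs to the set $\mathcal K$ of Lemma 6 for the polynomial $\Psi+\varepsilon'\lambda y_0$, with radius $2M$ and error $C\varepsilon'$, where $C$ depends only on $I$.

The union of these sets over the kept intervals does not depend on $\omega$. Its area is at most $M^{Cn^2}\varepsilon=\exp(C\ell^{3/20})\varepsilon$. So the set of $\lambda$ whose slice has measure greater than $\varepsilon\exp(\ell^{1/4})$ has measure at most $\exp(C\ell^{3/20}-\ell^{1/4})$. This is summable in $\ell$, and Borel–Cantelli applies. ∎

From now on $\omega$ also satisfies Proposition 7 for the two sequences $\varepsilon_\ell=e^{-4\ell}$ and $\varepsilon_\ell=e^{-\ell-\sqrt\ell}$.

## 5. The energy is bounded on branches

For $(\eta,u)\in\mathcal S$, the truncation $w=P_{\le M}u$ satisfies
$$L_0w+P_{\le M}f(w)=P_{\le M}\big(f(w)-f(u)-\eta w_t\big). \tag{12}$$
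By (4), it also satisfies $\|\partial_t^rw\|_\infty\le M^{2r}$ for $r\ge1$.

**Proposition 8.** *For all large $\ell$, the set $\{E(u):(\eta,u)\in\mathcal S,\ \eta\le e^{-5\ell}\}$ has outer measure at most $e^{-3\ell}$. Consequently there is $R$ such that $E\le R$ on every branch.*

*Proof.* Suppose $e^{-9\ell}\le\eta\le e^{-5\ell}$. Proposition 5 and (12) show that $E(u)\in\mathcal E_\ell(\omega,e^{-4\ell})$. By Proposition 7, these values form a set of outer measure at most $\exp(-4\ell+\ell^{1/4})$. The intervals $[e^{-9\ell'},e^{-5\ell'}]$ with $\ell'\ge\ell$ cover $(0,e^{-5\ell}]$, and summing gives the first claim.

Since $E(u)\le C\eta^{-2}$, the whole set $E(\mathcal S)$ has finite outer measure. By Lemma 2, the image of a branch under $E$ is an interval in $E(\mathcal S)$. It contains a value at most $C$, taken at $\eta=1$. Such intervals are uniformly bounded. ∎

Together with (5), this already gives a bounded $H^1$ solution of (1). It remains to prove smoothness.

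## 6. Smoothness

Call a site *resonant* for $u$ if $1\le|k|\le e^{\ell^2}$ and $|D(v)+\mu(u)|<\ell^{-20}$.

**Lemma 9.** *Let $(\eta,u)\in\mathcal S$ with $E(u)\le R$. Let $M'\ge M$, and let $N\le e^{\ell^2}$ be a positive integer. Suppose that every resonant site with $|k|\ge\sqrt{M'}$ has $|k|=N$. Then $\|P_{M'<|k|\le N/2}\,u\|$ is negligible.*

*Proof.* By (5), $u$ is bounded in $L^\infty\cap H^1$. Hence $V$ is bounded in $H^1(\mathbb T^2)$; in the Dirichlet and Neumann cases it is the even extension of an $H^1$ function. So $|\hat V(v)|\le C/|v|$ for $v\neq0$.

Given $M'<|k|\le N/2$, choose a power of two $p\ge1$ with $1/4<|k|p/N\le1/2$. Put $\tau=2\pi p/N$. Then
$$\tau\le\pi/M',\qquad e^{\mathrm iN\tau}=1,\qquad|e^{\mathrm ik\tau}-1|\ge1 .$$

We apply Lemma 3 with $\gamma=\ell^{-20}$. The set $Z$ contains no site whose time frequency has modulus $N$ or modulus less than $\sqrt{M'}$. So (i) holds. For (ii), we have $\#Z\le\ell^{63}$ and $\|\delta u\|\le\tau\sqrt R$. By Lemma 1(e), distinct sites of $Z$ are at distance at least $c\sqrt{M'}\ell^{-44}$. Since $M$ exceeds every fixed power of $\ell$, (ii) holds.

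Thus $\|\delta^\ell u\|$ is negligible. This norm bounds the part of $u$ on which $|e^{\mathrm ik\tau}-1|\ge1$. Only $O(\ell^2)$ values of $p$ are needed, and the lemma follows. ∎

Write $E_N(u)=\|P_{>N}u_t\|^2$ and $N_\ell=e^{2\sqrt\ell}$.

**Proposition 10.** *There is $\ell_0$ such that, for every branch $\mathcal C$ and every $\ell\ge\ell_0$,*
$$E_{N_\ell}\le e^{-\ell}\quad\text{on }\mathcal C. \tag{13}$$

*Proof.* We use the boundary bumping theorem [N, Ch. V]: if $\mathcal O$ is a nonempty proper closed subset of a compact connected metric space, then every component of $\mathcal O$ meets $\partial\mathcal O$.

On $\mathcal C$ the damping has a positive minimum. So Proposition 5 gives (13) for all $\ell$ beyond a threshold depending on $\mathcal C$. It therefore suffices to show that (13) for $3\ell$ implies (13) for $\ell$, whenever $\ell$ exceeds a threshold independent of $\mathcal C$.

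Assume (13) for $3\ell$, so that $E_{e^\ell}\le e^{-3\ell}$ on $\mathcal C$. Lemma 9 with $N=\lceil2e^\ell\rceil$ then gives, for points of $\mathcal C$ and $M'\ge M$:
$$\text{if no resonant site has }|k|\ge\sqrt{M'},\text{ then }E_{M'}(u)\le2e^{-3\ell}. \tag{14}$$

Suppose that $(\eta_*,u_*)\in\mathcal C$ has $E_{N_\ell}(u_*)>e^{-\ell}$. By Proposition 5, $\eta_*<e^{-5\ell}$. By (14), $u_*$ has a resonant site $v_*$ whose time frequency has modulus $N\ge e^{\sqrt\ell}$. Put
$$\mathcal O=\{(\eta,u)\in\mathcal C:\ \eta\le e^{-5\ell},\ |D(v_*)+\mu(u)|\le\ell^{-20}\}.$$

*There is only one resonance on $\mathcal O$.* With $\rho=\ell^2$ and $\gamma=2\ell^{-20}$, the bound in Lemma 1(d) is less than one. So at each point of $\mathcal O$, every resonant site $v$ has $|k|=N$. It then has $D(v)=D(v_*)$, because the difference is an integer of modulus less than one.

*A connected set on which the high-frequency energy varies.* Let $\mathcal C'$ be the component of $(\eta_*,u_*)$ in $\mathcal O$. By boundary bumping, it contains a point $(\eta_1,u_1)$ at which one of the two defining inequalities is an equality. If $\eta_1=e^{-5\ell}$, we use Proposition 5. Otherwise $u_1$ has no resonant site, and we use (14). In both cases $E_M(u_1)\le2e^{-3\ell}$.

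On the other hand, $E_M(u_*)>e^{-\ell}$. A second use of boundary bumping gives a connected set $\mathcal C''\subset\mathcal C'$, containing $(\eta_1,u_1)$, on which $E_M\le e^{-\ell}$ and $E_M$ attains the value $e^{-\ell}$.

*The truncations on $\mathcal C''$ are approximate solutions.* Let $(\eta,u)\in\mathcal C''$, and put $w=P_{\le M}u$ and $z=P_{>N/2}u$. By Lemma 9, $\|u-w-z\|$ is negligible. Also
$$\|z\|^2\le4N^{-2}e^{-\ell}\le4e^{-\ell-2\sqrt\ell}.$$
By Taylor's formula,
$$f(u)-f(w)=f_u(w)z+O(z^2)+O(|u-w-z|).$$
Since $M\le N/4$, the linear term has the same projection $P_{\le M}$ as $(P_{>N/4}f_u(w))z$. Faà di Bruno's formula and $\|\partial_t^rw\|_\infty\le M^{2r}$ give $\|\partial_t^\ell[f_u(w)]\|_\infty\le M^{3\ell}$. Hence
$$\|P_{>N/4}f_u(w)\|\le(4M^3/N)^\ell,$$
which is negligible. Finally, $\eta\|w_t\|\le M^2e^{-5\ell}$. By (12), $w$ is an $e^{-\ell-\sqrt\ell}$-solution.

*The contradiction.* The set $\mathcal C''$ is connected. By Proposition 7, $E(w)$ varies on it by at most $\exp(-\ell-\sqrt\ell+\ell^{1/4})$. By Proposition 8, $E(u)$ varies on it by at most $e^{-3\ell}$. So $E_M(u)=E(u)-E(w)$ varies by $o(e^{-\ell})$. But $E_M$ takes both the value $e^{-\ell}$ and a value at most $2e^{-3\ell}$ on $\mathcal C''$. This is impossible for large $\ell$, and none of the thresholds used depends on $\mathcal C$. ∎

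**Proof of Theorem B.** Branches reaching any $\eta$ exist by Lemma 2. By Proposition 10, the sums $\sum_j|\hat u(k,j)|^2$ decay faster than any power of $|k|$, uniformly on all branches.

For $|j|\ge C(1+|k|)$, equation (2) gives $|\hat u(k,j)|\le Cj^{-2}$. Split the sum over $j$ at $|j|=C(1+|k|)^p$ and use Cauchy–Schwarz on the first part. This gives
$$\sum_j|\hat u(k,j)|\le C_p(1+|k|)^{-p}\qquad\text{for every }p\geq1.$$
So all time derivatives of $u$ are continuous and uniformly bounded. The identity
$$u_{xx}=\omega^2u_{tt}+\eta u_t+mu+f(t,x,u)$$
then bounds all remaining derivatives on the original spatial domain, by induction on the number of $x$-derivatives. It also shows that $u\in C^1(\mathbb T^2)$, so parity gives the boundary conditions in the classical sense. Since $I$ was arbitrary, the theorem follows. ∎

**Proof of Theorem A.** Choose points $(\eta_i,u_i)$ on branches with $\eta_i\to0$. By Theorem B and the Arzelà–Ascoli theorem, a subsequence converges in $C^\infty$ to a solution $u$ of $L_0u+f(t,x,u)=0$. Then $u(\omega t,x)$ solves (1) and has period $2\pi/\omega$. ∎
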